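\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem*{ThA}{Theorem A}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}
\newtheorem{Con}{Open Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\MM}{\mathfrak M}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\rr}{\mathfrak r}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ind}{Ind}
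\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Multiplicity One and Index Bounds\\ for Area Variations under Legendrian Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract : }{\it Rivi\`ere's minmax theory for the area of Legendrian immersions of a surface $\Sigma$ in a closed Sasakian $5$-manifold produces Hamiltonian stationary maps carrying an integer multiplicity. We prove that this multiplicity is always one: the approximating surfaces converge strongly in $W^{1,2}$. For families with $d$ parameters we also prove that no area is lost when the conformal class degenerates, that the homology class is preserved, and that the Legendrian Morse index plus the genus of the limit is at most $d+\genus(\Sigma)$. The only conical singularities which can then occur are simply covered Schoen--Wolfson cones of Maslov class $\pm1$.}

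\medskip

\noindent{\bf Math. Class. 53D12, 49Q05, 58E12, 53C25, 49J35}

\section{Introduction}

\subsection{Foreword}

Let $(N^5,g,\alpha)$ be a closed Sasakian manifold, with horizontal distribution $H=\ker\alpha$, Reeb field $R$ and complex structure $J$ on $H$. We normalise by $\alpha(R)=1$ and $d\alpha=2g(J\cdot,\cdot)$ on $H$. A map $\La$ from a surface into $N^5$ is {\it Legendrian} if $\La^*\alpha=0$. This condition is preserved by the flows of the Hamiltonian vector fields
\[
X_F:=J\nabla^HF+2F\,R\ ,\qquad F\in C^\infty(N^5)\ .
\]
The Euler--Lagrange equation of the area under this constraint contains a Lagrange multiplier for which no estimate is available. One therefore works with variations in the target which are localised in the domain.

\begin{Dfi}\label{df-stat}
A continuous, weakly conformal, Legendrian map $\La\in W^{1,2}_{loc}(S,N^5)$ on a Riemann surface $S$ is called Hamiltonian stationary if
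\begin{equation}\label{stat}
\int_\om\nabla\La\cdot\nabla(X_F\circ\La)\,dx=0
\end{equation}
for every open $\om\Subset S$ and every $F$ with $\supp F\cap\La(\p\om)=\emptyset$.
\end{Dfi}

Such maps need not be smooth. Schoen and Wolfson \cite[Section 7]{SW} showed that the Hamiltonian stationary cones over closed Legendrian curves of $S^3\subset\C^2$ are, up to $U(2)$,
\begin{equation}\label{cones}
u_{p,q}(re^{i\vartheta})=\frac{r^{\sqrt{pq}}}{\sqrt{p+q}}\left(\sqrt q\,e^{ip\vartheta},\,i\sqrt p\,e^{-iq\vartheta}\right),\qquad p,q\ge1\ .
\end{equation}
The map $u_{p,q}$ has Maslov class $p-q$ and covers its image $\gcd(p,q)$ times. The image is a plane when $p=q$.

\subsection{The results of Rivi\`ere and of Pigati and Rivi\`ere}

Let $\Sigma$ be a closed connected oriented surface and $\MM$ the space of its $W^{2,4}$ Legendrian immersions into $N^5$. An {\it admissible family} $\mathcal A$ is a collection of compact subsets of $\MM$ which is invariant under isotopies of $\MM$. Its {\it width} is
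\[
\beta:=\inf_{A\in\mathcal A}\ \max_{\La\in A}\ \area(\La)\ .
\]
The main theorem of \cite{Riv} states that a positive width equals $\int_SN\,dvol_\La$. There $S$ is a closed Riemann surface with $\genus(S)\le\genus(\Sigma)$, the multiplicity $N$ belongs to $L^\infty(S,\mathbb N^*)$, and $\La$ satisfies definition~\ref{df-stat} with the weight $N$ inserted in (\ref{stat}). The surface $S$ may be disconnected, and its genus is the sum of the genera of its components. The regularity conjectured in \cite{Riv} has since been proved by Pigati and Rivi\`ere.

\begin{ThA}[\cite{PR}]
Let $(S,\La,N)$ satisfy the weighted form of definition~\ref{df-stat}, with $S$ not necessarily closed and $\La$ non constant on each component. Then $N$ is locally constant, and $\La$ is a smooth immersion away from a locally finite set of branch points and of conical singularities whose blow-ups are Schoen--Wolfson cones.
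\end{ThA}

These results do not determine $N$. They do not relate the homology class of $\La$ to $\mathcal A$, do not bound the Morse index, and allow all the cones (\ref{cones}). It is stressed in \cite{PR} that the equivalence of weak and strong $W^{1,2}$ convergence, which holds for minimizers \cite{SW}, is not a priori available for general critical points. The question of compactness under an index bound is also raised there. Without the Legendrian constraint, multiplicity one was proved in \cite{PR2} and index bounds in \cite{Mic,Riv-ind}.

\subsection{Main results}

We say that $\mathcal A$ has {\it dimension $d$} if it consists of the images of a class of continuous maps $\gamma:Y\to\MM$ which is closed under homotopy, the domains $Y$ being compact polyhedra of dimension at most $d$. Such a family is admissible. This covers the minmax over a homotopy class or a homology class of $\MM$.

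Let $\La$ be Hamiltonian stationary on a closed surface. Consider a Legendrian variation with $\alpha(\p_t\La)=2h$, which near each singular point is a Reeb translation with constant speed. By \cite{Oh,Kaj}, the second derivative of the area is
\begin{equation}\label{second}
Q_\La(h)=\int_S\left[(\Delta h)^2+b_\La(\nabla h,\nabla h)\right]dvol_\La\ ,
\end{equation}
where $b_\La$ is a smooth tensor on the regular set. For a Lagrangian surface in $\C^2$ one has $b_\La(e,e)=\langle Je,\vec H\rangle^2-2\langle\vec{\mathbb I}(e,e),\vec H\rangle$, with $\vec H=\operatorname{tr}\vec{\mathbb I}$. The {\it Legendrian index} $\Ind(\La)$ is the index of $Q_\La$ on smooth functions with compact support in the regular set.

\begin{Th}\label{th-1}
Let $\mathcal A$ be an admissible family with width $\beta>0$. Assume that $\mathcal A$ has finite dimension $d$, or that $\Sigma=S^2$. Then there are a closed Riemann surface $S$ with $\genus(S)\le\genus(\Sigma)$ and a Hamiltonian stationary map $\La:S\to N^5$, non constant on each component, such that
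\begin{itemize}
\item[i)] the width is achieved with multiplicity one:
\[
\area(\La)=\frac12\int_S|\nabla\La|^2\,dx=\beta\ ;
\]
\item[ii)] there are immersions $\La_k$ in the closure of $\bigcup_{A\in\mathcal A}A$ which converge to $\La$ as varifolds, as currents and, after reparametrisation, strongly in $W^{1,2}_{loc}$ away from finitely many points of $S$. In particular $\La_*[S]=(\La_k)_*[\Sigma]$ in $H_2(N^5,\Z)$ for large $k$.
\end{itemize}
If $\mathcal A$ has dimension $d$, then moreover
\begin{itemize}
\item[iii)] $\Ind(\La)+\genus(S)\le d+\genus(\Sigma)$;
\item[iv)] $\La$ has tangent maps at every point, and each of them coincides near the origin, up to $U(2)$ and a conformal change of variable, with some $u_{p,q}$ with $|p-q|\le1$.
\end{itemize}
\end{Th}

Tangent maps are non constant limits of rescalings; see section~\ref{ss-cones}. Theorem A applies to $\La$, but it is not used in the proof of i) and ii). The cones $u_{p,p+1}$ minimize area among Lagrangian discs \cite{GLO}, so no stability argument can shorten the list in iv). The case $d=0$ says that a positive infimum of the area in a component of $\MM$ is achieved in the same homology class, whatever the genus. For spheres, and without the statement on homology, this is in \cite{PR}.

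Multiplicity one needs no assumption on the family or on the genus.

\begin{Th}\label{th-2}
Let $\La_k$ be an admissible sequence of almost critical points (definition~\ref{df-adm}), or a sequence of non constant Hamiltonian stationary maps on $\Sigma$ with bounded area. Let $\iota_k$ be embeddings of the disc into $\Sigma$, conformal for the structures associated with $\La_k$. Then, away from finitely many points, a subsequence of $\La_k\circ\iota_k$ converges strongly in $W^{1,2}_{loc}$ to a Hamiltonian stationary map.
\end{Th}

The sequences constructed in \cite{Riv} are admissible in our sense. Hence {\it the function $N$ of \cite{Riv} equals $1$ for every admissible family}. Our arguments also give the compactness under an index bound asked for in \cite{PR}.

\begin{Th}\label{th-3}
Let $\La_k$ be non constant Hamiltonian stationary maps on $\Sigma$, with arbitrary conformal structures and bounded area. Assume that their index is bounded, counted among all local Hamiltonians (section~\ref{ss-seq}), including those which move the singular points. Then a subsequence converges, in the sense of theorem~\ref{th-1} ii), to a Hamiltonian stationary map on a closed surface of genus at most $\genus(\Sigma)$.
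\end{Th}

The existence theorems of \cite{Riv,PR} are stated for all admissible families, so the hypothesis of theorem~\ref{th-1} calls for a comment. In \cite[Section V]{Riv} degenerating conformal classes are treated by reference to the unconstrained case. However, an example of \cite{PR}, inspired by \cite{Orr}, shows that area can be lost in a collar, along a Reeb orbit. We check in section~\ref{ss-ex} that this happens for admissible sequences of exact critical points. Some information beyond criticality is therefore needed, and we use second order information. We have not been able to settle the remaining case.

\begin{Con}
Does theorem~\ref{th-1} i) hold in positive genus for admissible families which are not finite dimensional?
\end{Con}

We use the viscosity method of \cite{Riv-visc,Riv}. Section II produces almost critical points with a weak index bound. Section III gives density bounds at most points of these surfaces. Multiplicity one is proved in section IV. As in \cite{PR2} we run an induction on scales with quasiconformal maps. We do it at points where a maximal function of the tilt is small, so that every blow-up is planar; then neither the integrality of $N$ nor any regularity theory is needed. In section V we show that a non zero flux through a neck forces infinite index, and we complete the proofs.

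\section{Notations and preliminaries}

\subsection{Legendrian varifolds and the Heisenberg group}

We embed $N^5$ isometrically in some $\R^Q$. We write $d_H$ for the Carnot--Carath\'eodory distance and $B_r(p)$ for its open balls. Discs in the plane are denoted by $D_\rho(x)$, with $D_\rho=D_\rho(0)$ and $D=D_1$. We fix a cut-off function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Let $\nabla_H^jF$ be the array of $j$-th derivatives of $F$ along a fixed finite family of vector fields spanning $H$. For $0<r\le1$ let
\[
\|F\|_r:=\sum_{j=0}^{12}r^{j-2}\sup|\nabla^j_HF|\ .
\]
We view $X_F$ as a map into $\R^Q$. Since horizontal fields and their brackets span $TN^5$,
\begin{equation}\label{norms}
|\nabla_H^jX_F|\le C\,r^{1-j}\|F\|_r\quad(j\le2)\ ,\qquad\|F\|_{C^6}\le C\,r^{-10}\|F\|_r\ .
\end{equation}

A {\it Legendrian varifold} $\vv$ is a Radon measure on the bundle of Legendrian $2$-planes $\PP$. Its weight is $|\vv|$. We denote by $\delta\vv(F)=\int\dv_\PP X_F\,d\vv$ and $\delta^2\vv(F)$ the first two derivatives of its mass along the flow of $X_F$. Since $R$ is a Killing field, $\delta\vv(1)=0$. Given maps $\La_k$, the varifold of $\La_k|_\om$ is denoted by $\vv_{k,\om}$.

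The Heisenberg group is $\HH=\C^2\times\R$, with coordinates $(z=v+iw,\varphi)$ and contact form $\alpha_0=d\varphi+v\cdot dw-w\cdot dv$. The left invariant orthonormal frame $\p_{v_j}+w_j\p_\varphi$, $\p_{w_j}-v_j\p_\varphi$ identifies $H$ with $\C^2$. The dilations are $\dil_s(z,\varphi)=(sz,s^2\varphi)$ and the gauge is $\rr=(|z|^4+4\varphi^2)^{1/4}$. If $e_1,e_2$ is an orthonormal basis of $\PP$, then in $\HH$ the quantity $\dv_\PP X_F$ equals
\[
L_\PP F:=\sum_{j=1}^2\langle\p_{e_j}(i\nabla^HF),e_j\rangle\ .
\]
From $\nabla^H|z|^2=2z$ and $\nabla^H\varphi=-iz$ we get $L_\PP|z|^2=0$ and $L_\PP\varphi=2$.

By the Darboux theorem and compactness, each $p\in N^5$ has a chart $\Psi_p$, defined on a fixed neighbourhood of $0\in\HH$, such that $\Psi_p(0)=p$, $\Psi_p^*\alpha=\alpha_0$ and $d\Psi_p(0)$ is isometric on $H$. These charts and their inverses are uniformly bounded in $C^\infty$. In such a chart $\rr$ is comparable to $d_H(p,\cdot)$. The field $X_F$ depends only on the contact form, and $\dv_\PP X_F=\frac12\operatorname{tr}_\PP\mathcal L_{X_F}g$ involves only $g|_H$. Hence
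\begin{equation}\label{chart}
\dv_\PP X_F=L_\PP F+O\left(\rr\,|\nabla_H^2F|+|\nabla_HF|+|F|\right)\ .
\end{equation}

A {\it blow-up at scales} $s_k\to0$ is a sequence $\Psi_k(q)=\Psi_{p_k}(q_k\cdot\dil_{s_k}q)$ with $q_k\to0$. Then $s_k^{-2}\Psi_k^*g$ converges on $H$, smoothly on compact sets, to the metric of $\HH$. For $F\in C_c^\infty(\HH)$ the map $\Psi_k$ sends $X_F$ to $X_{F_k}$, where $F_k=s_k^2\,F\circ\Psi_k^{-1}$, and $\|F_k\|_{s_k}$ is bounded. Composing a blow-up on the right with bounded left translations and with dilations of bounded ratio gives another blow-up.

\subsection{Almost critical points with an index bound}\label{ss-seq}

For $\La\in\MM$ let $T:\Sigma\to\wedge^2\R^Q$ be the unit tangent $2$-vector. As in \cite{Riv} we put
\[
\WW(\La):=\int_\Sigma(1+|dT|^2)^2\,dvol_\La\ ,\qquad E_\ep:=\area+\ep^4\,\WW\ .
\]
These are smooth functionals on the Banach manifold of all $W^{2,4}$ immersions. Under a variation $\xi$, the metric and $T$ vary by $O(|d\xi|)$, and $dT$ varies by $O(|\nabla d\xi|+|dT||d\xi|)$. If $\xi=X\circ\La$, then expanding $d\La$ in a horizontal frame gives $|d\xi|\le C|\nabla_HX|$ and $|\nabla d\xi|\le C|\nabla_H^2X|+C(1+|dT|)|\nabla_HX|$. So for $\om$ open and $\supp F\cap\La(\p\om)=\emptyset$,
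\begin{equation}\label{varW}
|d\WW(\La)\cdot\mathbf 1_\om X_F|\le C\int_\om\left[(1+|dT|^2)^2|\nabla_HX_F|+(1+|dT|^2)^{3/2}|\nabla_H^2X_F|\right]dvol_\La\ .
\end{equation}

\begin{Dfi}\label{df-adm}
A sequence $\La_k\in\MM$ with bounded area is an admissible sequence of almost critical points if, for some $\ep_k\to0$, we have $\ep_k^4\,\WW(\La_k)\log\ep_k^{-1}\to0$ and
\begin{equation}\label{crit}
|dE_{\ep_k}(\La_k)\cdot\mathbf 1_\om X_F|\le e^{-1/\ep_k}\,\|F\|_{C^6}
\end{equation}
whenever $\om$ is open and $\supp F\cap\La_k(\p\om)=\emptyset$.
\end{Dfi}

In \cite{Riv} the differential is bounded by $e^{-1/\ep_k^2}$ for a Finsler norm in which $\mathbf 1_\om X_F\circ\La_k$ has size at most $C\ep_k^{-1}\|F\|_{C^3}$. This implies (\ref{crit}).

A {\it local Hamiltonian} at a continuous Legendrian $W^{1,2}$ map $\La$ is a finite cover of the domain by closed sets $A_a$, together with functions $F_a\in C^\infty(N^5)$ such that $\supp(F_a-F_b)\cap\La(A_a\cap A_b)=\emptyset$. A pair $(\om,F)$ as above is an example. Local Hamiltonians can be added by refining the covers. Suppose that $F_{a,t}$ depends linearly on $t\in\R^{d+1}$. For small $t$ we define $\Phi^t\La$ on $A_a$ by composing $\La$ with the time one flow of $X_{F_{a,t}}$. Near each point of the domain this is the composition with a single contactomorphism. In particular $\Phi^t\La\in\MM$ if $\La\in\MM$.

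\begin{Dfi}\label{df-unst}
Given $d$, we call $\La$ $K$-unstable if there is such a family with the following properties: $\|F_{a,t}\|_{C^6}\le K|t|$; the sets $\supp(F_{a,t}-F_{b,t})$ are at Riemannian distance more than $1/K$ from $\La(A_a\cap A_b)$; and all eigenvalues of the Hessian of $t\mapsto\area(\Phi^t\La)$ at $t=0$ are less than $-1/K$.
\end{Dfi}

This is an open condition in $\MM$, and it becomes weaker as $K$ increases.

\begin{Prop}\label{pr-seq}
For every admissible family $\mathcal A$ there is an admissible sequence of almost critical points $\La_k$, in the closure of $\bigcup_{A\in\mathcal A}A$, with $\area(\La_k)\to\beta$. If $\mathcal A$ has dimension $d$, we can require that $\La_k$ is not $k$-unstable.
\end{Prop}

The proof combines Struwe's monotonicity argument \cite{Str} with a general position argument of the kind used in \cite{FG,MN}.

\medskip

\noindent{\bf Proof of proposition~\ref{pr-seq}.} Let $b(\sigma)$ be the minmax value of $\area+\sigma\WW$. It is non decreasing, and it tends to $\beta$ as $\sigma\to0$ because the members of $\mathcal A$ are compact. Since $b'$ is integrable near $0$, there are arbitrarily small points of differentiability $\sigma$ at which $\sigma m\log\sigma^{-1}$ is arbitrarily small, where $m:=b'(\sigma)+3$.

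Fix $K\ge1$. Take such a $\sigma=\ep^4$ with $\sigma$, $\sigma m\log\sigma^{-1}$ and $b(\sigma)-\beta$ less than $1/K$, and with $\sigma m$ small in terms of $K$ and $d$. Write $E=E_\ep$, $b=b(\sigma)$ and $\eta=e^{-1/\ep}$. Let $\mathcal C$ be the closed set of those $\La$ in the closure of $\bigcup A$ such that
\[
|E(\La)-b|\le1/K\ ,\qquad\WW(\La)\le2m\ ,\qquad\La\mbox{ is not $K$-unstable}\ .
\]
The last condition is omitted if no dimension is given. It suffices to find a point of $\mathcal C$ satisfying (\ref{crit}). Assume that there is none.

\smallskip

{\it Step 1: a first order deformation.} Each point of $\mathcal C$ has a neighbourhood, in the manifold of all immersions, on which some field $\La\mapsto\mathbf 1_\om X_F\circ\La$ with $\|F\|_{C^6}\le1$ is defined, is smooth, and decreases $E$ at rate more than $\eta$. We use the zero field outside $\mathcal C$ and glue with a locally Lipschitz partition of unity. This gives a field $\mathcal X$ with $dE\cdot\mathcal X\le0$ everywhere and $dE\cdot\mathcal X\le-\eta$ on $\mathcal C$.

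Along its flow we have $|\p_t\,d\La(e)|\le C|d\La(e)|$ for each $e\in T\Sigma$. The second derivatives of $\La$ then satisfy a linear differential inequality, so the flow is complete. The form $\p_t\La^*\alpha$ is a bounded multiple of $\La^*\alpha$, so the flow is an isotopy of $\MM$. By (\ref{varW}), $|\p_t\WW|\le C\WW$.

For small $h>0$ choose $A\in\mathcal A$ with $E+h\WW\le b+(m-1)h$ on $A$. At the points of $A$ where $E\ge b-h$ we have $\WW\le m$. Let $A'\in\mathcal A$ be the image of $A$ at time $\sqrt h$. Consider a trajectory which ends at a point of $A'$ with $E\ge b-h$. Along it $\WW\le2m$ and $|E-b|\le1/K$. Moreover $E$ drops by at most $mh<\eta\sqrt h$, so the trajectory is not contained in $\mathcal C$. If no dimension is given this is a contradiction, since $\max_{A'}E\ge b$. Otherwise the trajectory contains a $K$-unstable point.

\smallskip

{\it Step 2: a second order deformation.} Say that $\La'$ is $\kappa$-close to $\La$ if $|\La'-\La|+|d\La'-d\La|_{g_\La}<\kappa$ on $\Sigma$. Let $\La$ be $K$-unstable with area at most $\beta+2$. The Jacobians of the flows defining $\Phi^t$, as functions of $t$, of the point and of the plane, are bounded in $C^3$ by $C(K)$. So there is $\kappa=\kappa(K)>0$ with the following property. If $\La'$ is $\kappa$-close to $\La$ and $|t|\le\kappa$, then $\Phi^t\La'$ is defined, is $C(K)|t|$-close to $\La'$, and $t\mapsto\area(\Phi^t\La')$ has Hessian at most $-1/(2K)$. The second fundamental form transforms affinely under a diffeomorphism, so $t\mapsto\WW(\Phi^t\La')$ has $C^2$ norm at most $C(K)\WW(\La')$. Since $\sigma m$ is small, it follows that
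\begin{equation}\label{conc}
\nabla_t^2E(\Phi^t\La')\le-\frac1{4K}\qquad\mbox{if }\ \WW(\La')\le3m\,C(K)^{d+1}\ .
\end{equation}

Write $A'=\gamma(Y)$ and $Y_0=\{E\circ\gamma\ge b-h\}$. Take a fine triangulation of $Y$. Let $\mathcal U_j$ be the set of those open stars, in the barycentric subdivision, of barycentres of $j$-simplices which meet $Y_0$. The members of $\mathcal U_j$ are pairwise disjoint, and $\mathcal U_0,\dots,\mathcal U_d$ together cover $Y_0$. By step 1, for $h$ small, we may assume that on each such star $U$ we have $\WW\circ\gamma\le3m$ and that $\gamma$ is $\kappa/2$-close to one $K$-unstable immersion. Let $\Phi_U^t$ be the corresponding deformation. Choose $\psi_U\in C_c(U,[0,1])$ such that the sets $\{\psi_U=1\}$ cover $Y_0$.

We modify $\gamma$ successively for $j=0,\dots,d$. For $y\in U\in\mathcal U_j$ let $G(y)\in\R^{d+1}$ be the gradient of $t\mapsto E(\Phi_U^t\gamma(y))$ at $0$, where $\gamma$ is the current map. Since $\dim Y\le d$, there is a nowhere vanishing continuous $\tilde G$ with $|\tilde G-G|\le h/(d+2)$ on $\supp\psi_U$. We replace $\gamma(y)$ by $\Phi_U^{t(y)}\gamma(y)$, where $t(y)=-\tau\,\psi_U(y)\,\tilde G(y)/|\tilde G(y)|$. Here $\tau=\tau(K,d)\le1$ is so small that (\ref{conc}) applies at every stage. Each modification is a homotopy, and it changes $E(\gamma(y))$ by at most
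\[
\frac h{d+2}-\frac{\tau^2\psi_U(y)^2}{8K}\ .
\]
At the end $E\circ\gamma<b$ outside $Y_0$, and $E\circ\gamma\le b+mh-\tau^2/(8K)$ on $Y_0$. For small $h$ this contradicts the definition of $b$.\hfill$\Box$

\section{The almost monotonicity formula}

\subsection{A pointwise inequality}

On $\HH\setminus\{0\}$ write
\[
Z:=|z|^2+2i\varphi=e^{\ell+i\theta}\ ,\qquad\ell=\log\rr^2\ ,\quad|\theta|\le\pi/2\ .
\]
The Hamiltonians $\chi(\ell)\,\theta$ were introduced in \cite{Riv-mono} and used for varifolds in \cite{Riv,PR}. A particular choice of $\chi$ gives a pointwise sign.

\begin{Lm}\label{lm-point}
For $s>0$ let $\chi=\rr^2/(s^2+\rr^2)$ and $F_s=\chi\,\theta$. Then for every Legendrian plane
\[
L_\PP F_s\ge\frac14\,\frac{s^2}{(s^2+\rr^2)^2}+2\chi^2\,|\nabla^\PP\theta|^2\ .
\]
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-point}.} Since $\nabla^H\operatorname{Im}Z=-J\nabla^H\operatorname{Re}Z$, we have $\nabla^H\theta=-J\nabla^H\ell$. Put $a=\nabla^\PP\ell$ and $b=\nabla^\PP\theta$. As $H=\PP\oplus J\PP$,
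\[
|a|^2+|b|^2=|\nabla^H\ell|^2=4\rr^{-2}\cos\theta\ .
\]
From $L_\PP Z=4i$ the chain rule gives $L_\PP\log Z=4i/Z-i(a+ib)\cdot(a+ib)$. That is,
\begin{equation}\label{Ll}
L_\PP\ell=4\rr^{-2}\sin\theta+2a\cdot b\ ,\qquad L_\PP\theta=2|b|^2\ .
\end{equation}
Hence, with primes denoting derivatives in $\ell$,
\[
L_\PP(\chi\theta)=4\chi'\,\rr^{-2}(\cos\theta+\theta\sin\theta)+2(\chi-\chi')|b|^2+(2\chi'-\chi'')\,\theta\,a\cdot b\ .
\]
Our $\chi$ satisfies $\chi'=\chi(1-\chi)$. So $\chi-\chi'=\chi^2$ and $0\le2\chi'-\chi''\le3\chi'$. Moreover $\cos\theta+\theta\sin\theta\ge1$ and $|\theta\,a\cdot b|\le2\rr^{-2}|\theta|\cos\theta\le\rr^{-2}\pi^2/8$. The lemma follows since $4-3\pi^2/8>1/4$.\hfill$\Box$

\begin{Lm}\label{lm-mono}
There are $r_0,C>0$, depending only on $N^5$, with the following property. Let $\vv$ be a Legendrian varifold, $p\in N^5$ and $r\le r_0$. Assume that for all $t\le r$ and $F\in C_c^\infty(B_t(p))$
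\[
|\vv|(B_t(p))\le Mt^2\ ,\qquad|\delta\vv(F)|\le e(t)\,t^2\,\|F\|_t\ .
\]
Then for $0<s\le r$, in the chart $\Psi_p$,
\[
\frac{|\vv|(B_s(p))}{s^2}+\int_{B_{r/C}(p)\setminus B_s(p)}|\nabla^\PP\theta|^2\,d\vv\le C\Big[\frac{|\vv|(B_r(p))}{r^2}+Mr+\sum_{j\ge0}e(2^{-j}r)\Big]\ .
\]
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-mono}.} Let $\zeta_j=\zeta(2^jC_0\rr/r)$, with $C_0$ so large that $\supp\zeta_j\subset B_{2^{-j}r}(p)$. We have $|\nabla_H^nF_s|\le C_n\rr^{2-n}/(s^2+\rr^2)$. Therefore $|\delta\vv(F_s(\zeta_j-\zeta_{j+1}))|\le Ce(2^{-j}r)$. For fixed $s$, the functions $\dv_\PP X_{F_s\zeta_j}$ are bounded uniformly in $j$, so their integrals tend to $0$. Summing over $j$ gives $\delta\vv(F_s\zeta_0)\le C\sum_je(2^{-j}r)$. The error in (\ref{chart}) is $O(1/\rr)$, and its integral is at most $CMr$. Where $\zeta_0\ne1$ we have $|L_\PP(F_s\zeta_0)|\le Cr^{-2}$. Where $\zeta_0=1$ we use lemma~\ref{lm-point}. This proves the claim for $s\le r/C$, and it is trivial for larger $s$.\hfill$\Box$

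\subsection{Density bounds at good points}

The next definition contains all that we use about first variations.

\begin{Dfi}\label{df-good}
Let $\La_k$ be continuous, weakly conformal, Legendrian $W^{1,2}$ maps into $N^5$, and let $G_k$ be Borel subsets of their domains. The sequence is good if there are $\Theta,r_1>0$ and $\delta_k\to0$ such that the following holds for $x\in G_k$, $r\le r_1$, $B=B_r(\La_k(x))$ and every relatively compact open set $\om$:
\begin{itemize}
\item[(a)] $|\vv_{k,\om}|(B)\le\Theta r^2$;
\item[(b)] if $x\in\om$ and $\La_k(\p\om)\cap B=\emptyset$, then $|\vv_{k,\om}|(B)\ge r^2/\Theta$;
\item[(c)] if $\supp F\subset B\setminus\La_k(\p\om)$, then $|\delta\vv_{k,\om}(F)|\le\delta_k\,r^2\,\|F\|_r$.
\end{itemize}
\end{Dfi}

This property is inherited, with the same constants, by restrictions and conformal reparametrisations. By (a), the area of $G_k\cap\La_k^{-1}(B_r(q))$ is at most $4\Theta r^2$ for every $q$ and every $r\le r_1/2$.

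\begin{Lm}\label{lm-good}
An admissible sequence of almost critical points is good, for sets $G_k$ such that $\area(\La_k|_{\Sigma\setminus G_k})\to0$. A sequence of non constant Hamiltonian stationary maps on closed connected surfaces, with bounded area, is good with $G_k$ equal to the whole domain.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-good}.} We select the points as in \cite{Pig,Riv}. Let $\mu_k$ and $\pi_k$ be the images under $\La_k$ of $dvol$ and of $\ep_k^4(1+|dT|^2)^2dvol$. Put $\gamma_k^2=\pi_k(N^5)/\log\ep_k^{-1}$. Then $\gamma_k\log\ep_k^{-1}\to0$ and $\pi_k(N^5)/\gamma_k\to0$. Let $G_k$ be the preimage of the set of points $p$ such that
\[
\pi_k(B_r(p))\le\gamma_k\,\mu_k(B_{5r}(p))\qquad\mbox{for all }r>0\ .
\]
By the Vitali covering lemma, $\Sigma\setminus G_k$ has area at most $\pi_k(N^5)/\gamma_k$.

Fix $p\in\La_k(G_k)$ and let $M=1+\sup_tt^{-2}\mu_k(B_t(p))$. This is finite because $\La_k$ is a $C^1$ immersion of a compact surface. Let $\supp F\subset B_r(p)\setminus\La_k(\p\om)$. For $r\ge\ep_k$ we use (\ref{norms}), (\ref{varW}), (\ref{crit}) and H\"older's inequality. For $r<\ep_k$ we use $|\delta\vv_{k,\om}(F)|\le C\int_\om|dT||X_F|\,dvol$ and H\"older's inequality. We get $|\delta\vv_{k,\om}(F)|\le CM\,e_k(r)\,r^2\|F\|_r$, where
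\[
e_k(r)=\begin{cases}\gamma_k+\gamma_k^{3/4}\,\ep_k/r+\ep_k^{-12}e^{-1/\ep_k}&\mbox{if }\ep_k\le r\le1\ ,\\ \gamma_k^{1/4}\,r/\ep_k&\mbox{if }r<\ep_k\ .\end{cases}
\]
The sums $\sum_je_k(2^{-j}r)$ tend to $0$ uniformly in $r\le1$. If $\La_k(\p\om)\cap B_r(p)=\emptyset$, lemma~\ref{lm-mono} gives
\[
s^{-2}|\vv_{k,\om}|(B_s(p))\le Cr^{-2}|\vv_{k,\om}|(B_r(p))+C(r+o(1))M\qquad(s\le r\le r_0)\ .
\]
Take first $\om=\Sigma$ and $r$ small and fixed. Absorbing the last term, we bound $M$ independently of $p$ and of large $k$. This gives (a) and (c). Now take $r_1$ such that $CMr_1\le1$, and let $s\to0$. If $p\in\La_k(\om)$ the lower limit of the left-hand side is at least $\pi$, because $B_s(p)$ contains the image of an intrinsic ball of radius $s$. This gives (b).

For a Hamiltonian stationary map the same proof applies, with $e_k=0$, whenever $p$ is not the image of one of the finitely many singular points given by theorem A. The corresponding points $x$ are dense, so (a) and (b) extend to all points. Property (c) is trivial.\hfill$\Box$

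\section{The limit of the area density}

\subsection{Continuity and absolute continuity}

Let $(\La_k,G_k)$ be a good sequence on $D$. Constants may now depend on $\Theta$ and $r_1$, and $c_Q>0$ is a small constant of this kind. Given $s_k>0$, put $\nu_k=\frac12s_k^{-2}|\nabla\La_k|^2dx$. We call the sequence {\it normalised} if
\[
\sup_k\nu_k(D)<\infty\ ,\quad\nu_k(D\setminus G_k)\to0\ ,\quad\nu_k\rightharpoonup\nu\mbox{ in }D\ ,\quad u_k\to u\mbox{ in measure}\ ,
\]
where we are in one of two cases:
\begin{itemize}
\item[1)] $s_k=1$, $\nu_k(D)\le c_Q$ and $u_k=\La_k$;
\item[2)] $u_k=\Psi_k^{-1}\circ\La_k$ for a blow-up $\Psi_k$ at scales $s_k\to0$, and $u$ takes values in $\HH$. It is understood that the measure of the set where $u_k$ is undefined tends to $0$.
\end{itemize}
For $\psi$ smooth with compact support, $\psi\circ u_k$, extended by zero, is bounded in $W^{1,2}$.

Convergence in measure of a subsequence is automatic in case 1). {\it It is also automatic in case 2) if $0\in G_k$ and $u_k(0)=0$.} Indeed, the functions $s_k^{-1}d_H(\La_k(0),\La_k)$ have bounded Dirichlet integral. They have bounded oscillation on some circle $\p D_{\rho_k}$ with $1/2<\rho_k<3/4$, and their minimum there is bounded by (b). So they are bounded in $W^{1,2}$, and we conclude by Rellich's theorem applied to the functions $\psi\circ u_k$.

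By the theorems of Fubini and Fatou, for every centre and almost every radius there is a subsequence which has bounded energy on the corresponding circle and converges uniformly there. The limit is a horizontal curve, equal to $u$ almost everywhere. We call such circles {\it good}. The following consequence will be used several times.
\begin{equation}\label{circles}
\begin{minipage}{0.85\textwidth}\it
If $\om$ is open and $\om_0\subset\om$ is compact, there is a finite union of discs $\om'$, with $\om_0\subset\om'\Subset\om$, such that a subsequence converges uniformly on $\p\om'$.
\end{minipage}
\end{equation}

The next two lemmas follow the scheme of \cite[Section IV]{Riv} and \cite{Pig}. We prove them because we need them at arbitrary scales.

\begin{Lm}\label{lm-conf}
Let $D'\Subset D$ be a disc and $t>0$. Assume that $\La_k(\p D')\subset B_{ts_k}(q_k)$ and $ts_k\le5\sqrt{c_Q}$. Then for large $k$
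\[
\nu_k(D')\le Ct^2\qquad\mbox{and}\qquad\La_k(G_k\cap D')\subset B_{Cts_k}(q_k)\ .
\]
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-conf}.} We may assume that $D'$ meets $G_k$. By (b),
\[
\La_k(G_k\cap D')\subset\overline{B_{R_k}(q_k)}\ ,\qquad R_k:=s_k\big(t+\sqrt{\Theta\,\nu_k(D')}\big)\le C\sqrt{c_Q}\ .
\]
In the chart $\Psi_{q_k}$ let $F_k=\varphi\,[\zeta(\rr/C_0R_k)-\zeta(\rr/C_0ts_k)]$, with $C_0$ a large constant. It vanishes near $\La_k(\p D')$. Since $R_k/s_k$ is bounded, so is $\|F_k\|_{R_k}$. Hence (c), used at a point of $G_k\cap D'$, gives $\delta\vv_{k,D'}(F_k)=o(s_k^2)$. By (\ref{chart}) and $L_\PP\varphi=2$, we have $|\dv_\PP X_{F_k}|\le C$ everywhere. If $c_Q$ is small, we also have $\dv_\PP X_{F_k}\ge1$ on $\overline{B_{R_k}}\setminus B_{Cts_k}$. Therefore
\[
\nu_k(D')\le C\,\nu_k\big(\La_k^{-1}B_{Cts_k}(q_k)\big)+C\,\nu_k(D\setminus G_k)+o(1)\le Ct^2+o(1)\ .
\]
This in turn gives $R_k\le Cts_k$.\hfill$\Box$

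\begin{Lm}\label{lm-limit}
The limit $u$ of a normalised sequence is continuous and Legendrian, and belongs to $W^{1,2}_{loc}$. Moreover:
\begin{itemize}
\item[i)] $\frac12|\nabla u|^2dx\le\nu\le C|\nabla u|^2dx$, and $(\diam u(D_\rho(x)))^2\le C\int_{D_{2\rho}(x)}|\nabla u|^2$ whenever $D_{2\rho}(x)\Subset D$;
\item[ii)] if $x_k\in G_k$ and $x_k\to x\in D$, then $u_k(x_k)\to u(x)$;
\item[iii)] $u_*\nu(B_r(q))\le Cr^2$ for all $q$ and $r$, and either $u$ is constant or all its fibres are totally disconnected;
\item[iv)] let $\mathbf m$ be a limit of the images of $\mathbf 1_{G_k}\nu_k$ under $x\mapsto(x,du_k(T_xD))$. Its first marginal is $\nu$, it is carried by the pairs $(x,\PP)$ with $\PP$ based at $u(x)$, and
\begin{equation}\label{young}
\int_{\{x\in\om\}}\dv_\PP X_F\ d\mathbf m(x,\PP)=0
\end{equation}
for $\om\Subset D$ open and $F$ compactly supported away from $u(\p\om)$.
\end{itemize}
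\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-limit}.} The Legendrian condition and the lower bound for $\nu$ follow from the weak convergence of the functions $\psi\circ u_k$. Choose a good circle $\p D'=\p D_{\rho'}(x)$, with $\rho<\rho'<2\rho$, on which the length $l$ of $u$ satisfies $l^2\le10\int_{D_{2\rho}(x)}|\nabla u|^2$. Lemma~\ref{lm-conf} applies with any $t$ slightly larger than $l$ (than $Cl$ in case 2). Thus $\nu(D_\rho(x))\le C\int_{D_{2\rho}(x)}|\nabla u|^2$. Averaging in $x$ and letting $\rho\to0$ gives $\nu\le C|\nabla u|^2dx$.

The functions $(s_k^{-1}d_H(q_k,\La_k)-Ct)^+$ vanish on $\p D'$ and on $G_k\cap D'$. Their Dirichlet integral on $D'$ is at most $2\nu_k(D\setminus G_k)$, so they tend to $0$ in $W^{1,2}_0(D')$. This proves the diameter bound, and hence continuity. Letting $\rho\to0$ in the second conclusion of lemma~\ref{lm-conf}, along arbitrary subsequences, gives ii).

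The bound in iii) follows from ii) and (a). It implies that for $0<2r'<r$ the function
\begin{equation}\label{cap}
\psi=\min\left\{1,\frac{\log^+(r/d_H(q,u))}{\log(r/r')}\right\}\qquad\mbox{satisfies}\qquad\int_D|\nabla\psi|^2\le\frac C{\log(r/r')}\ .
\end{equation}
If $u$ is not constant, fix $r$ so that $\psi=0$ on some disc, and let $r'\to0$. Since $\psi=1$ on $u^{-1}(q)$ and a non trivial continuum has positive capacity, $u^{-1}(q)$ contains no such continuum.

The first claims in iv) follow from ii). For (\ref{young}), apply (\ref{circles}) with $\om_0=\om\cap u^{-1}(\supp F)$ and pass to the limit in (c) on $\om'$. In case 1) we first split $F$ into functions with small support. If a support contains the image of no point of $G_k$, the first variation is $O(\nu_k(D\setminus G_k))$ and (c) is not needed.\hfill$\Box$

\subsection{Planar blow-ups}

Let $\PP_0=\{w=0,\ \varphi=0\}\subset\HH$, identified with $\R^2$ by the coordinate $v$. The {\it tilt} of a Legendrian plane of $\HH$ is $\mathfrak e(\PP)=|\nabla^\PP w|^2$. It is invariant under left translations and dilations. The Jacobian of $v$ on $\PP$ is at least $1-\mathfrak e(\PP)$. We write $\mathfrak e_k(x)$ for the tilt of $du_k(T_xD)$, and $\Jac u=|\p_1u\wedge\p_2u|$.

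We call a normalised sequence in case 2) {\it planar} if $u(0)=0$ and $\mathbf 1_{G_k}\mathfrak e_k\,\nu_k\to0$ locally in $D$. We call it {\it flat with multiplicity} $N$ if, in addition, $u$ is the restriction of a linear isomorphism $L:\R^2\to\PP_0$ and $\nu=N|\det L|\,dx$. Here $N$ is a real number.

\begin{Lm}\label{lm-flat}
There is a constant $K_0$ such that, for every normalised sequence, $\nu=N\Jac u\,dx$ with $1\le N\le K_0$. For almost every $x_0$ with $\Jac u(x_0)>0$ there is a flat sequence with multiplicity $N(x_0)$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-flat}.} Write $\nu=f\,dx$. Let $x_0$ be a Lebesgue point of $f$ and an $L^2$ Lebesgue point of $\nabla u$. Using the chart $\Psi_{u(x_0)}$ or a left translation, assume $u(x_0)=0\in\HH$. By lemma~\ref{lm-limit} i), the maps $y\mapsto\dil_{1/\rho}u(x_0+\rho y)$ are equicontinuous as $\rho\to0$. Their $z$ components converge in $W^{1,2}$ to a linear map $L$. Any limit is Legendrian and vanishes at $0$. So the image of $L$ is isotropic and the limit is $(L,0)$.

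Take $\rho_j\to0$ and let $k_j\to\infty$ fast enough. Then $\La_{k_j}(x_0+\rho_j\,\cdot)$, with scales $\rho_js_{k_j}$, is a normalised sequence with limit map $(L,0)$ and limit measure $f(x_0)\,dy$. We apply lemma~\ref{lm-limit} iii) to it. If $L$ has rank at most one, $L(D)$ is covered by $C/r$ balls of radius $r$ for every small $r$, and so $f(x_0)=0$. If $L$ has rank two we get $f(x_0)\le K_0\Jac u(x_0)$. Since $f\ge\frac12|\nabla u|^2\ge\Jac u$, the first claim follows.

In the case of rank two, a unitary rotation brings the image of $L$ to $\PP_0$. The function $F_0=\varphi+v\cdot w$ has $\nabla^HF_0=2w$ and $L_\PP F_0=2\mathfrak e(\PP)$. Both $F_0$ and $\nabla^HF_0$ vanish on $\PP_0$. Hence $L_\PP(\psi F_0)=2\psi\,\mathfrak e(\PP)$ at points of $\PP_0$, for any cut-off function $\psi$. Now (\ref{young}) shows that $\mathfrak e=0$ almost everywhere for $\mathbf m$.\hfill$\Box$

\medskip

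We call a continuous $W^{1,2}_{loc}$ map $f$ between planar domains {\it quasiregular} if $|\nabla f|^2\le2K_0|\det\nabla f|$ and $\det\nabla f$ does not change sign. Both orientations are allowed. We use the following classical facts \cite{AIM}. Non constant quasiregular maps are open and discrete, and their local degrees are non zero and of one sign. Quasiregular maps with bounded energy are locally equicontinuous. The injective ones on $D_2$ with $f(0)=0$ and $|f(1)|=1$ form a normal family whose limits are injective.

\begin{Lm}\label{lm-planar}
The limit of a planar sequence takes values in $\PP_0$ and is quasiregular.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-planar}.} The argument is close to the treatment of codimension zero in \cite{PR1}. Since the tilt tends to zero, $w\circ u=0$. Then $\varphi\circ u=0$ because $u$ is Legendrian. Let $\om\Subset D$ be open and $a\in C_c^\infty(\R^2\setminus u(\p\om),\R^2)$. We use (\ref{young}) with $F=-a(v)\cdot w$, cut off away from $\PP_0$. Since $\mathbf m$ is carried by planes tangent to $\PP_0$, this gives $\int_\om(\dv a)\circ u\,d\nu=0$. So $u_*(\mathbf 1_\om\nu)$ is a constant multiple of Lebesgue measure on each component of $\R^2\setminus u(\p\om)$.

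Assume that $u$ is not constant and let $x\in D$. The fibre through $x$ is totally disconnected. So $x$ has arbitrarily small open neighbourhoods $\om$ with $u(x)\notin u(\p\om)$. On the component of $\R^2\setminus u(\p\om)$ containing $u(x)$ the constant is positive, because $u$ is not constant near $x$. Hence this component is contained in $u(\om)$, and $u$ is open.

By Sto\"\i low's theorem \cite{LP}, an open planar map with totally disconnected fibres is a holomorphic function composed with a homeomorphism. Its local degree therefore has a constant sign. An open $W^{1,2}$ planar map is differentiable almost everywhere, by the Gehring--Lehto theorem \cite{AIM}. So $\det\nabla u$ does not change sign. The distortion bound follows from lemmas~\ref{lm-limit} i) and~\ref{lm-flat}.\hfill$\Box$

\subsection{Multiplicity one}

\begin{Lm}\label{lm-one}
Every flat sequence has multiplicity $N=1$.
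\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-one}.} We show that $v\circ u_k$ is injective on a set carrying almost all the area.

\smallskip

{\it Step 1: the choice of the set.} On $D_{9/10}$ let $\sigma_k=(\mathbf 1_{G_k}\mathfrak e_k+\mathbf 1_{D\setminus G_k})\,\nu_k$. Choose $\eta_k\to0$ with $\sigma_k(D_{9/10})<\eta_k^2$. Let $G_k'$ be the set of points $x\in G_k\cap D_{1/10}\cap\supp\nu_k$ such that
\[
\sigma_k(D_\rho(x))\le\eta_k\,\nu_k(D_\rho(x))\qquad\mbox{for all }0<\rho\le4/5\ .
\]
By the Besicovitch covering theorem, $\nu_k(D_{1/10}\setminus G_k')\to0$. For $x\in G_k'$ and $\rho\le4/5$ define on $D$
\[
f_{k,x,\rho}(y):=\frac{v(u_k(x+\rho y))-v(u_k(x))}{\nu_k(D_\rho(x))^{1/2}}\ ,
\]
with the value $0$ where $u_k$ is undefined.

Take any $x_k\in G_k'$ and any $\rho_k\le4/5$. Consider the maps $\La_k(x_k+\rho_k\,\cdot)$, with scales $s_k\nu_k(D_{\rho_k}(x_k))^{1/2}$ and with the blow-up translated to $u_k(x_k)$. The origin is a good point and is mapped to $0$. By the definition of $G_k'$, a subsequence is normalised and planar. By lemmas~\ref{lm-flat} and~\ref{lm-planar}, along this subsequence $f_{k,x_k,\rho_k}$ converges in measure to a quasiregular map $f$, and the limit measure $\hat\nu$ satisfies
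\begin{equation}\label{model}
f(0)=0\ ,\qquad\hat\nu(D)\le1\ ,\qquad\tfrac12|\nabla f|^2dy\le\hat\nu\le K_0|\det\nabla f|\,dy\ .
\end{equation}

\smallskip

{\it Step 2: induction on the scales.} Let $\mathcal Q$ be the set of injective quasiregular maps $f:D_2\to\R^2$ with $f(0)=0$ and $1/K_0\le|f(D)|\le1$. It is a normal family whose limits are injective. We measure distances by $\int_D\min\{1,|f-f'|\}$.

There is $\eta>0$ such that every quasiregular $f$ satisfying (\ref{model}) and $\dist(f,\mathcal Q)\le\eta$ is injective on $D_{1/2}$. Otherwise a sequence $f_n$ of counterexamples converges locally uniformly in $D$ to an injective map. For large $n$, the degree of $f_n$ on $D_{3/4}$ is then $\pm1$ at every point of $f_n(D_{1/2})$. The local degrees are non zero and have the same sign, so $f_n$ is injective on $D_{1/2}$. This is a contradiction.

We claim that for large $k$, all $x\in G_k'$ and all $\rho\le4/5$,
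\begin{equation}\label{induct}
\dist(f_{k,x,\rho},\mathcal Q)\le\eta\quad\Longrightarrow\quad\dist(f_{k,x,\rho/4},\mathcal Q)\le\eta\ .
\end{equation}
If not, apply step 1 to a sequence of counterexamples. The limit $f$ is injective on $D_{1/2}$. In particular $\hat\nu(D_{1/4})>0$, and $f_{k,x_k,\rho_k/4}$ converges in measure to $\hat\nu(D_{1/4})^{-1/2}f(\cdot/4)$. By (\ref{model}) this map belongs to $\mathcal Q$, which is a contradiction.

Since the original sequence is flat, $f_{k,x,4/5}$ converges to $(\pi N|\det L|)^{-1/2}L\in\mathcal Q$, uniformly in $x\in G_k'$. Let $\rho_j=4^{-j}\cdot4/5$. From (\ref{induct}) we obtain, for large $k$,
\[
\dist(f_{k,x,\rho_j},\mathcal Q)\le\eta\qquad\mbox{for all }x\in G_k'\mbox{ and all }j\ge0\ .
\]

\smallskip

{\it Step 3: injectivity.} Suppose that for infinitely many $k$ there are $x_k\ne x_k'$ in $G_k'$ with $v(u_k(x_k))=v(u_k(x_k'))$. Choose $j_k\ge0$ so that $y_k=(x_k'-x_k)/\rho_{j_k}$ satisfies $1/16<|y_k|\le1/4$. Along a subsequence $y_k\to y\ne0$, and $f_{k,x_k,\rho_{j_k}}$ converges to a map $f$ which is injective on $D_{1/2}$. The points $y_k$ are good for the rescaled sequence. So lemma~\ref{lm-limit} ii) gives $f(y)=0=f(0)$, a contradiction.

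Thus $v\circ u_k$ is injective on $G_k'$ for large $k$. By lemma~\ref{lm-limit} ii), the image of $G_k'$ lies in arbitrarily small neighbourhoods of $L(\overline{D_{1/10}})$. The area formula gives
\[
N\,|L(D_{1/10})|=\lim_k\int_{G_k'}(1-\mathfrak e_k)\,d\nu_k\le\limsup_k\int_{G_k'}|\det\nabla(v\circ u_k)|\,dx\le|L(D_{1/10})|\ .
\]
Hence $N\le1$, and $N\ge1$ by lemma~\ref{lm-flat}.\hfill$\Box$

\begin{Prop}\label{pr-strong}
For every normalised sequence, $\nu=\frac12|\nabla u|^2dx$ and $u$ is Hamiltonian stationary. The functions $\psi\circ u_k$ converge strongly in $W^{1,2}_{loc}$, and the varifolds of $u_k|_\om$ converge to that of $u|_\om$ for $\om\Subset D$.
\end{Prop}

\noindent{\bf Proof of proposition~\ref{pr-strong}.} By lemmas~\ref{lm-flat} and~\ref{lm-one},
\[
\nu=\Jac u\,dx\le\tfrac12|\nabla u|^2dx\le\nu\ .
\]
So $u$ is weakly conformal and the energies converge locally. This gives the strong convergence, and hence the convergence of the varifolds. Then (\ref{young}) becomes (\ref{stat}).\hfill$\Box$

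\medskip

\noindent{\bf Proof of theorem~\ref{th-2}.} By lemma~\ref{lm-good} the sequence is good. A limit of the area measures has finitely many atoms of mass at least $c_Q$. Proposition~\ref{pr-strong} applies near any other point. Stationarity on arbitrary relatively compact open subsets of the complement follows from (\ref{circles}) and (c), as in lemma~\ref{lm-limit} iv).\hfill$\Box$

\section{Proof of theorems~\ref{th-1} and~\ref{th-3}}

In sections V.1 to V.3, $(\La_k,G_k)$ is a good sequence on $\Sigma$, with varying conformal structures. We assume that $\area(\La_k)\to\beta>0$, that the area of $\Sigma\setminus G_k$ tends to $0$, and that one of the following holds:
\begin{itemize}
\item[(I)] for some $d$ and every $K$, only finitely many $\La_k$ are $K$-unstable;
\item[(S)] $\Sigma=S^2$.
\end{itemize}
In the setting of theorem~\ref{th-1}, such a sequence is given by proposition~\ref{pr-seq} and lemma~\ref{lm-good}. In the setting of theorem~\ref{th-3}, the index bound means that for some $d$ no $\La_k$ is $K$-unstable for any $K$. A subsequence then satisfies our assumptions by lemma~\ref{lm-good}, and $\beta>0$ by (b).

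\subsection{A non zero flux forces infinite index}

The mechanism behind the next lemma is that the Reeb field of $\HH$ is the bracket of two Killing fields.

\begin{Lm}\label{lm-flux}
Let $\ww$ be a Legendrian varifold in a neighbourhood $U$ of $p$. Assume that $|\ww|(B_r(p))\le Cr^2$ for small $r$, and that $\delta\ww(F)=0$ for $F\in C_c^\infty(U\setminus\{p\})$. Then there is $\lambda\in\R$ such that $\delta\ww(F)=\lambda F(p)$ for all $F\in C_c^\infty(U)$. If $\lambda\ne0$, then for every $r>0$ there is $F\in C_c^\infty(B_r(p)\setminus\{p\})$ with $\delta^2\ww(F)<0$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-flux}.} If $F(p)=0$, then $\delta\ww(F)=\delta\ww(F\zeta(\rr/t))=O(t^{-1}\cdot t^2)$ for all small $t$. This gives the first claim.

Blow up at $p$. We obtain a limit $\ww_0$ in $\HH$ with $|\ww_0|(\{\rr<r\})\le Cr^2$ for all $r$, and $\delta\ww_0(F)=\lambda F(0)$. Second variations pass to the limit under blow-up. So it suffices to find $F\in C_c^\infty(\HH\setminus\{0\})$ with $\delta^2\ww_0(F)<0$.

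Choose a loop $c_0\in C_c^\infty(\R,\C^2)$ with $\lambda\int\langle c_0',ic_0\rangle>0$. For small $\tau>0$ let
\[
c(\ell)=c_0(\tau\ell)\ ,\qquad F=\langle c(\ell),z\rangle\ .
\]
For constant $a\in\C^2$, the field $K_a:=X_{\langle a,z\rangle}$ generates left translations, and so commutes with $\nabla^H$. We write $K_c$ for $K_a$ evaluated at $a=c(\ell)$. Then
\[
\nabla^HF=c+\langle c',z\rangle\nabla^H\ell\ ,\qquad X_F=K_c+\langle c',z\rangle J\nabla^H\ell\ .
\]
Along the flow of $X_F$, the coordinate $z$ becomes $z+t\xi+\frac12t^2X_F\xi+O(t^3)$, where $\xi=i\nabla^HF$. The area of a Legendrian plane is that of its projection to $\C^2$. Hence
\[
\delta^2\ww_0(F)=\int\left[\dv_\PP(X_F\xi)+O(|\nabla_H\xi|^2)\right]d\ww_0\ ,\qquad|\nabla_H\xi|\le C\tau/\rr\ .
\]
Now let
\[
G=\langle c',z\rangle\,K_c\ell-\int_\ell^\infty\langle c',ic\rangle\ .
\]
It has compact support, and near the origin it equals the constant $-\int\langle c_0',ic_0\rangle$. Since $X_Fz=\xi$, both $X_F(\nabla^HF)$ and $\nabla^HG$ are equal to
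\[
(K_c\ell)\,c'+\langle c',ic\rangle\nabla^H\ell+\langle c',z\rangle\,K_c(\nabla^H\ell)
\]
up to finitely many remainder terms. Each remainder is a smooth function which is homogeneous of degree $-1$ under dilations, multiplied by a function of $\ell$ which is $O(\tau^2)$ together with its derivative. Therefore $\dv_\PP(X_F\xi)=L_\PP G+O(\tau^2\rr^{-2})$.

All the errors are supported in $\{\ell\in\supp c\}$. This set is covered by $O(1/\tau)$ dyadic shells, and $\int\rr^{-2}d|\ww_0|\le C$ on each of them. We conclude that
\[
\delta^2\ww_0(F)=\delta\ww_0(G)+O(\tau)=-\lambda\int\langle c_0',ic_0\rangle+O(\tau)\ ,
\]
which is negative for small $\tau$.\hfill$\Box$

\begin{Lm}\label{lm-neck}
Let $U\subset N^5$ be open and let $\om_k\subset\Sigma$ be connected open sets with piecewise smooth boundary. Assume that $\p\om_k$ is the disjoint union of a closed set $\Gamma_k$ with $\La_k(\Gamma_k)\cap U=\emptyset$, and of Jordan curves $c_k^1,\dots,c_k^n$ whose images converge to points $p_1,\dots,p_n$. If $\vv_{k,\om_k}\rightharpoonup\ww$, then $\delta\ww(F)=0$ for all $F\in C_c^\infty(U)$.

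If $\Gamma_k=\emptyset$, then either $\ww=0$ or $|\ww|(N^5)\ge c_*$, where $c_*>0$ depends only on $\Theta$, $r_1$ and $N^5$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-neck}.} By (a), $|\ww|(B_r(q))\le4\Theta r^2$ for $r\le r_1/2$. By (c), $\delta\ww$ vanishes on $U\setminus\{p_1,\dots,p_n\}$. So lemma~\ref{lm-flux} applies at each $p_i\in U$.

Assume (I), and suppose that $\lambda\ne0$ at one of these points. Then there are $F_0,\dots,F_d$ with disjoint supports in $U\setminus\{p_1,\dots,p_n\}$ and with $\delta^2\ww(F_j)<0$. Use the local Hamiltonians $(\om_k,\sum t_jF_j)$. The Hessian of the area is diagonal, and its entries converge to $\delta^2\ww(F_j)$. So $\La_k$ is $K$-unstable for a fixed $K$ and all large $k$. This contradicts (I).

Assume (S). Each $c_k^i$ bounds a disc disjoint from $\om_k$. A limit $\ww_i$ of the varifolds of these discs satisfies $\delta\ww_i(F)=\lambda_iF(p_i)$ for all $F\in C^\infty(N^5)$. Taking $F=1$ gives $\lambda_i=0$. The union of $\om_k$ with the closed discs has its boundary in $\Gamma_k$. So $\ww+\sum\ww_i$ is stationary in $U$, and hence so is $\ww$.

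Finally let $\Gamma_k=\emptyset$ and $\ww\ne0$. Since $|\ww|$ has no atoms, there are $x_k\in G_k\cap\om_k$ with $\La_k(x_k)\to q\notin\{p_1,\dots,p_n\}$. By (b), $|\ww|(B_s(q))\ge s^2/(4\Theta)$ for small $s$. Lemma~\ref{lm-mono}, with $e=0$ and $r$ small in terms of $\Theta$ and $r_1$, gives the lower bound.\hfill$\Box$

\subsection{Convergence without loss of area}

We prove theorem~\ref{th-1} i) and ii), and theorem~\ref{th-3}. We mark points as in Gromov's compactness theorem \cite{Hum}. Fix $r\le r_1/8$ with $200\,\Theta r^2<\min\{c_Q,c_*,\beta\}$.

For $x\in G_k$ let $\om_x$ be the component of $\La_k^{-1}(B_r(\La_k(x)))$ containing $x$. By (b) its area is at least $r^2/\Theta$. We mark a maximal set of points $x\in G_k$ for which the $\om_x$ are pairwise disjoint. Their number is bounded, and we may assume that it is constant. Every $x\in G_k$ is joined to a marked point by a path whose image lies in $B_{3r}(\La_k(x))$. By (a) and the choice of $r$, there are at least three marked points.

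Let $\Omega\subset\Sigma$ be a disc or an annulus which contains at most one marked point and whose boundary curves have images of diameter at most $r$. Then $\La_k(G_k\cap\Omega)$ lies in three balls of radius $4r$. Hence for large $k$
\begin{equation}\label{small}
\area(\La_k|_\Omega)\le200\,\Theta r^2<\min\{c_Q,c_*\}\ .
\end{equation}

We apply the Deligne--Mumford compactness theorem \cite{Hum} to the marked Riemann surfaces. Along a subsequence we obtain a closed Riemann surface $\tilde S$, a finite set $\mathcal Z\subset\tilde S$ of nodal points grouped in pairs $x^\pm$, and embeddings $\iota_k$ into $\Sigma$ of sets exhausting $\tilde S\setminus\mathcal Z$, with the following properties.
\begin{itemize}
\item The pulled back conformal structures converge smoothly, and the marked points converge to distinct points of $\tilde S\setminus\mathcal Z$.
\item For small $\rho$ and large $k$, the complement of $\iota_k(\tilde S\setminus\bigcup_{x\in\mathcal Z}D_\rho(x))$ consists of one annulus without marked points for each pair $x^\pm$.
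\item The dual graph, whose vertices are the components of $\tilde S$ and whose edges are the pairs $x^\pm$, is connected. Its first Betti number is $\genus(\Sigma)-\genus(\tilde S)$.
\end{itemize}

By the Courant--Lebesgue lemma and (\ref{small}), each point of $\tilde S\setminus\mathcal Z$ has a neighbourhood on which $\La_k\circ\iota_k$ has area at most $c_Q$. We use isothermal coordinates which converge smoothly and apply proposition~\ref{pr-strong}. A subsequence of $\La_k\circ\iota_k$ converges strongly in $W^{1,2}_{loc}(\tilde S\setminus\mathcal Z)$ to a continuous, weakly conformal, Legendrian map $\La$ of finite energy.

The map $\La$ extends continuously to each $x\in\mathcal Z$. To see this, assume that $\La$ is not constant on the component of $x$. By lemma~\ref{lm-limit} iii) it is then nowhere locally constant there, so every point is a limit of good points. Take good circles shrinking to $x$ on which the length of $\La$ tends to $0$. Let $A$ be the annulus between any two of them. By (b) and lemma~\ref{lm-limit} ii), $\La(A)$ lies within distance $(\Theta\area(\La|_A))^{1/2}$ of $\La(\p A)$. Since $\La(A)$ is connected, its diameter tends to $0$ as the outer circle shrinks. Thus $\La\in C^0\cap W^{1,2}(\tilde S,N^5)$.

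By a diagonal argument we choose radii $\rho_k\to0$ with two properties. The images under $\La_k\circ\iota_k$ of the circles $\p D_{\rho_k}(x)$, $x\in\mathcal Z$, converge to $\La(x)$. Outside these discs, $\La_k\circ\iota_k-\La$ tends to $0$ in $W^{1,2}$. The remaining annuli of $\Sigma$ satisfy (\ref{small}), so their area tends to $0$ by lemma~\ref{lm-neck}. Hence $\area(\La)=\beta$, and $\La_k\to\La$ as varifolds and as currents. Integral cycles of bounded mass which converge weakly are eventually homologous to their limit \cite{FF}. This gives the statement on homology.

It remains to check (\ref{stat}) when $\om$ meets $\mathcal Z$. By (\ref{circles}) we may assume that $\om$ is a finite union of discs, that $\p\om$ avoids $\mathcal Z$, and that the convergence is uniform on $\p\om$. We then apply lemma~\ref{lm-neck} to the image under $\iota_k$ of each component of $\om\setminus\bigcup_{x\in\mathcal Z}\overline{D_{\rho_k}(x)}$, with $U$ a small neighbourhood of $\supp F$.

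Finally we let $S$ be the union of the components of $\tilde S$ on which $\La$ is not constant.\hfill$\Box$

\subsection{The index bound}\label{ss-index}

Assume (I), and suppose that $Q_\La$ is negative definite on a space of dimension $d+1+\genus(\Sigma)-\genus(S)$. Let $\mathcal Z'$ be the union of $\mathcal Z$ and of the singular set of $\La$. It is finite by theorem A.

In dimension two, the functions which are constant near a given point are dense in $W^{2,2}$, by a logarithmic cut-off of the linear part. By (\ref{second}) we may therefore assume that the functions $h$ of our space are locally constant near $\mathcal Z'$. We extend them by $0$ to $\tilde S$. The jumps $h(x^+)-h(x^-)$ define a $1$-cochain on the dual graph. On a subspace of dimension $d+1$ this cochain is a coboundary. Adding a constant to $h$ on a component does not change $Q_\La(h)$. We thus obtain a linear family $h_t$, $t\in\R^{d+1}$, on which $Q_\La$ is negative definite and such that $h_t(x^+)=h_t(x^-)$ at every node.

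We now represent $h_t$ by a local Hamiltonian, so that $h_t=F_{a,t}\circ\La$ on $A_a$. For $x\in\mathcal Z'\cap S$ choose disjoint neighbourhoods $\om^x$ with $\La(x)\notin\La(\p\om^x)$. Choose $F^x$ equal to $1$ near $\La(x)$ and supported away from $\La(\p\om^x)$. The function
\[
h_t-\sum_xh_t(x)\,\mathbf 1_{\om^x}\,F^x\circ\La
\]
has compact support in $S\setminus\mathcal Z'$. By a partition of unity it is a finite sum $\sum_i\mathbf 1_{\om_i}F_{i,t}\circ\La$. Here the $\om_i\Subset S\setminus\mathcal Z'$ are discs on whose closures $\La$ is an embedding, and $F_{i,t}$ is linear in $t$ and supported away from $\La(\p\om_i)$.

Adding these pieces gives the local Hamiltonian. We may take its function to be the constant $h_t(x)$ on a very small disc around each $x\in\mathcal Z'$, and the constant $h_t$ on each component of $\tilde S\setminus S$. By (\ref{circles}) we may assume that all interfaces lie on finitely many good circles.

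We transport this cover to $\Sigma$ by $\iota_k$, and use the constant $h_t(x^+)=h_t(x^-)$ on the annulus of each node. The convergence is uniform on the interfaces, so for large $k$ this is a local Hamiltonian at $\La_k$, with uniform bounds. The annuli move by isometries, and the varifolds of the other pieces converge. Hence the Hessians of $t\mapsto\area(\Phi^t\La_k)$ converge to $t\mapsto Q_\La(h_t)$. So $\La_k$ is $K$-unstable for a fixed $K$ and infinitely many $k$. This contradicts (I) and proves theorem~\ref{th-1} iii).\hfill$\Box$

\subsection{The conical singularities}\label{ss-cones}

Fix a conformal coordinate centred at a point $0\in S$. Put $p_0=\La(0)$ and $A(\rho)=\area(\La|_{D_\rho})$. Given $\rho_k\to0$, consider the maps $\La(\rho_k\,\cdot)$ with scales $s_k=A(\rho_k)^{1/2}$ and blow-up $\Psi_{p_0}\circ\dil_{s_k}$. By lemma~\ref{lm-good} all points are good, and a subsequence is normalised. It converges locally uniformly and strongly to a Hamiltonian stationary map $u:D\to\HH$. We call $u$ a {\it tangent map} if it is not constant.

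\smallskip

{\it Existence.} It suffices to find $\rho_k\to0$ with $A(\rho_k/2)\ge cA(\rho_k)$ for some $c>0$. If there is no such sequence, $A(\rho)$ decays faster than any power of $\rho$. By lemma~\ref{lm-limit} i), we then have $\La(D_\rho)\subset B_{\rho^n}(p_0)$ for every $n$ and small $\rho$. The function (\ref{cap}), with $r'=\rho^n$, equals $1$ on $D_\rho$, vanishes on a fixed disc, and has energy at most $C/(n\log\rho^{-1})$. But the capacity of $D_\rho$ relative to that disc is at least $c/\log\rho^{-1}$. This is a contradiction for large $n$.

\smallskip

{\it Classification.} The images of blow-ups are classified in \cite{PR}. We give a short argument which also identifies the parametrisation. Since $\HH$ covers closed Sasakian manifolds, theorem A shows that $u$ is a smooth immersion away from a locally finite set. By lemma~\ref{lm-limit} iii), $u^{-1}(0)$ contains finitely many regular points, so it is discrete.

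By lemma~\ref{lm-mono}, $|\nabla(\theta\circ\La)|^2$ is integrable near $0$. Hence $\theta\circ u$ is a constant $\theta_0$. Use (\ref{stat}) on a small disc, with a non increasing cut-off $F=\chi(\ell)$. By (\ref{Ll}) we have $L_\PP F=4\chi'\rr^{-2}\sin\theta_0$ along $u$, and so $\theta_0=0$. Thus $\varphi\circ u=0$. Since $\nabla^H\varphi=-iz$, the position vector is tangent to the Lagrangian surface $u\subset\C^2$.

This surface is therefore locally a cone, and $\log|u|$ is harmonic on a punctured disc. By B\^ocher's theorem, $|u|=r^\gamma$ in a suitable conformal coordinate $re^{i\vartheta}$. Conformality then gives $\p_ru\parallel u$. So $u=r^\gamma\,\Gamma(\vartheta)$, where $\Gamma$ is a closed Legendrian curve in $S^3$ of constant speed $\gamma$. By the classification of Schoen and Wolfson, $u=u_{p,q}$ near $0$, up to $U(2)$.

\smallskip

{\it Stability.} Since $\Ind(\La)$ is finite, $Q_\La\ge0$ on functions supported in a small punctured neighbourhood of $0$. It follows that $Q_u\ge0$ in a punctured neighbourhood of $0$. Indeed, a negative direction for $u$ is a sum of pairs $(\om_i,F_i)$, as in section~\ref{ss-index}. By uniform and varifold convergence, it gives negative directions for $\La$ on arbitrarily small annuli.

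We conclude with the computation of \cite[Section 7]{SW}. On the cone $u_{p,q}$ let $\varrho$ be the distance to the vertex, and let $s\in\R/2\pi\sqrt{pq}\,\Z$ be the arc length on the link. Then (\ref{second}) reads
\[
Q_u(h)=\int\Big[(\Delta h)^2-\frac{(p-q)^2}{pq}\,\frac{(\p_sh)^2}{\varrho^4}\Big]\,\varrho\,d\varrho\,ds\ .
\]
Take $h=\varrho\,\psi(\tau\log\varrho)\cos(ls/\sqrt{pq})$, with $l$ a positive integer and $0\ne\psi\in C_c^\infty((-\infty,0))$. Then
\[
Q_u(h)=\frac{\pi\sqrt{pq}}\tau\left[\frac{(l^2-p^2)(l^2-q^2)}{p^2q^2}\int\psi^2+O(\tau)\right]\ .
\]
If $|p-q|\ge2$, we choose $l$ strictly between $p$ and $q$ and get $Q_u(h)<0$ for small $\tau$. Hence $|p-q|\le1$. This proves iv) and completes the proof of theorem~\ref{th-1}.\hfill$\Box$

\subsection{Criticality alone does not control the collars}\label{ss-ex}

Hamiltonian stationary tori in $S^5$ which converge to a Hopf fibre were found in \cite{PR}. We check that this occurs within definition~\ref{df-adm}. For $(a,b)\in(\R/2\pi\Z)^2$ let
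\[
\La_n(a,b)=\frac1{\sqrt{2n+2}}\left(e^{i(nb+a)},\ e^{i(nb-a)},\ \sqrt{2n}\,e^{-ib}\right)\in S^5\subset\C^3\ .
\]
These are Legendrian immersions of area $4\pi^2\sqrt{n/(n+1)}$.

The functional $E_\ep$ is invariant under reparametrisation. So its derivative along a Legendrian variation $\xi$ depends only on $h=\alpha(\xi)/2$. Since $\La_n$ is an orbit of a torus in $U(3)$, this linear form in $h$ is translation invariant. It is therefore a multiple of $\int h$. It vanishes for $h=1$, because the Reeb flow is isometric. Hence $\La_n$ is a critical point of every $E_\ep$.

If $\ep_n\to0$ fast enough, $(\La_n)$ is thus an admissible sequence, in our sense and in that of \cite{Riv}. Its area tends to $4\pi^2$. Its images converge to a Hopf fibre, and every Legendrian $W^{1,2}$ map into that fibre is locally constant. So all weak limits and all bubbles are constant, and the whole area is lost. Hypothesis (I) can therefore not be removed in positive genus.

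\end{document}
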